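\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{A 1-handle obstruction from Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a smooth homotopy $4$-sphere can be built without $1$-handles, or without $3$-handles, then its Khovanov skein lasagna module is one-dimensional in bidegree $(0,0)$. The proof uses the Kirby color to construct eigenmaps of the full twist, and shows that these obey a conservation law at each $1$-handle. Combined with OpenAI's recent computation for exotic $4$-spheres, this gives closed simply connected $4$-manifolds that require both $1$-handles and $3$-handles, a negative answer to Problem 4.18 of Kirby's list.
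\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed smooth manifold is \emph{geometrically simply connected} if it has a handle decomposition without $1$-handles. In dimensions at least five, handle trading shows that every closed simply connected manifold has this property. Whether the same holds in dimension four is Problem 4.18 of Kirby's list \cite{Kir97}. Casson found compact contractible $4$-manifolds that need $1$-handles (see the remarks on that problem), but his argument uses the fundamental group of the boundary. The best-known closed candidate, the Dolgachev surface \cite{HKK86}, turned out not to need them \cite{Yas08,Akb12}.

The skein lasagna module $\Sk(X)$ of Morrison--Walker--Wedrich \cite{MWW22} is a bigraded vector space that extends Khovanov homology to oriented $4$-manifolds. It contains a distinguished element $e_X\in\Sk^{0,0}(X)$, the class of the empty filling. We extract from it an obstruction to geometric simple connectivity, using the \emph{Kirby color} of Hogancamp--Rose--Wedrich \cite{HRW22}.

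\subsection{The obstruction}

\begin{mainthm}[Obstruction]\label{thm:A}
Let $\Sigma$ be an oriented homotopy $4$-sphere that has a handle decomposition without $1$-handles, or one without $3$-handles. Then
\[
\Sk^{0,0}(\Sigma)=\Q\, e_\Sigma\neq 0,\qquad \Sk^{h,*}(\Sigma)=0\quad\text{for }h>0 .
\]
\end{mainthm}

We apply this to the following recent result, quoted in the form recorded by Akhmedov--Park \cite[\S2]{AP26}.

\begin{thm}[{OpenAI \cite[Theorems 1.1(1) and 1.2]{Ope26}}]\label{thm:input}
There is an oriented homotopy $4$-sphere $X$ for which $\Sk^{0,0}(X)$ is infinite-dimensional.
\end{thm}

\begin{mainthm}[Kirby's Problem 4.18]\label{thm:B}
Let $X$ be as in Theorem~\ref{thm:input}. Every handle decomposition of $X$ contains both $1$-handles and $3$-handles. The same holds for $X\#\Sigma'$, for every homotopy $4$-sphere $\Sigma'$.
\end{mainthm}

Theorem~\ref{thm:B} is our only result that depends on the preprint \cite{Ope26}. We use that work as a black box, and need only the inequality $\dim\Sk^{0,0}(X)\geq2$.

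\begin{remark}
Exoticness alone only excludes decompositions of $X$ that have neither $1$-handles nor $3$-handles. The smooth $4$-dimensional Poincar\'e conjecture is the conjunction of two statements: that every homotopy $4$-sphere is geometrically simply connected, and the weak generalized Property R conjecture \cite[\S9]{GST10}. By Theorem~\ref{thm:B}, the first is false. By Theorem~\ref{thm:A}, the second cannot be disproved by computing $\Sk^{0,0}$ of a homotopy sphere.
\end{remark}

\begin{remark}
The closest earlier results assume that $\Sigma$ dissolves after adding a definite manifold. Ren--Willis \cite[Proposition 6.17]{RW24} prove $\Sk(\Sigma)\cong\Q$ when $\Sigma$ dissolves in a sum of suitably oriented projective planes. Akhmedov--Park \cite[Theorem 1]{AP26} allow an arbitrary smoothing of such a sum, and reach conclusions that include those of Theorem~\ref{thm:A}. Geometrically simply connected homotopy spheres are not known to satisfy either hypothesis.
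\end{remark}

\subsection{Doubles of 2-handlebodies}

If $\Sigma$ has no $3$-handles, then the complement $W$ of its $4$-handle is a contractible $2$-handlebody with double $DW=\Sigma\#(-\Sigma)$. Theorem~\ref{thm:A} follows from the next result and the connected sum formula.

\begin{mainthm}\label{thm:C}
Let $W$ be a compact connected oriented $4$-manifold built from handles of index at most two, with $H_2(W;\Q)=0$.
\begin{enumerate}
\item The class $e_W$ is nonzero.
\item If $W$ is simply connected, then the image of $\Sk^{h,q}(W)\to\Sk^{h,q}(DW)$ is zero for $h>0$, and has dimension at most one for $(h,q)=(0,0)$.
\end{enumerate}
\end{mainthm}

Passing to the double is an idea from the study of ribbon cobordisms in Floer theory \cite{Zem19,DLVW22}. There one concludes with a formula for surgery along homologically essential loops. The following subsection provides our substitute for that formula.

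\subsection{Projectors and the Kirby color}

Rozansky's projector $P^-$ and its dual $P^+$ are infinite complexes of tangles, with maps $P^-\to\one\to P^+$ \cite{Roz10}. The first models strands passing over a $1$-handle \cite{Roz10,Wil21}. By Sullivan--Zhang \cite{SZ24}, the second models strands encircled by a $0$-framed $2$-handle, as happens in $DW$.

Let $K\subset\#^k(S^1\times S^2)$ be the attaching link of $W$. Take a cable of $K$ with an even number of alternately oriented strands along each component. Write $D(Z;Z')$ for its complex with $Z$ inserted at the $1$-handles and $Z'$ inserted along the individual cables; see Definition~\ref{def:D}.

\begin{mainthm}[Comparison of projectors]\label{thm:D}
If the components of $K$ are linearly independent in rational homology, then the composite
\[
D(P^-;P^-)\longrightarrow D(P^-;\one)\longrightarrow D(P^-;P^+)
\]
is a quasi-isomorphism.
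\end{mainthm}

The Kirby color enters through its universal property. It is a colimit of cables along dotted cups, so one functional on a Kirby-colored knot yields compatible functionals on all of its cables. For the $(+1)$-framed unknot, these are maps $\alpha_0,\alpha_2,\ldots$ from the identity tangle to the full twist, defined on every even number of strands and commuting with cups. The cone of $P^-\to P^+$ disappears wherever the ratios $\alpha_j/\alpha_0$ with $j>0$ act locally nilpotently. We show that the squares of these ratios define polynomial functions on words in the components of $K$, and that each $1$-handle imposes a relation on such words. The homological hypothesis then forces the functions to vanish.

\begin{remark}
Eigenmaps of full twists, and products of their cones, come from Elias--Hogancamp \cite{EH17}. Ren--Willis \cite[\S6.11]{RW24} used functionals on the skein lasagna module of the projective plane to define cobordism maps, and the $\alpha_j$ are local versions of those maps. Their nontriviality rests on a theorem of Ren \cite{Ren23}. The main new ingredient is the conservation law of \S\ref{sec:conservation}.
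\end{remark}

\subsection*{Conventions}
Manifolds are smooth and coefficients are rational. We grade Khovanov homology in the classical way: it does not depend on framings, a surface $F$ has $q$-degree $\chi(F)$, and a dot has $q$-degree $-2$. Our $\Sk(X)$ is therefore the module $\Sk^2_0(-X;\Q)$ of \cite{MWW22}, with $q$ reversed on null-homologous fillings. This makes no difference to the statements above.

\section{Background}

In this section we fix notation and state the known results that we use.

\subsection{Tangles and complexes}

We use $\mathfrak{gl}_2$ foams, so that cobordism maps have no sign ambiguity \cite{Bla10,MWW22}. Unless stated otherwise, tangles have an even number of alternately oriented endpoints at the top and at the bottom. For such boundaries the foam category is equivalent to Bar-Natan's category of crossingless tangles and dotted cobordisms \cite{BN05,BHPW23}, and we use the language of the latter.

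A tangle and its complex are denoted by the same symbol. We write $Y\star Z$ for $Y$ stacked on top of $Z$, $Y\sqcup Z$ for juxtaposition, and $\overline Y$ for the reflection of a tangle in a horizontal plane. Infinite complexes are always glued using direct sums. The identity on $n$ strands is $\one_n$, and the \emph{left-handed} full twist is $T_n$. We often omit the subscript.

We write $\Hom$ for the bigraded space of chain maps up to homotopy. For bounded $Y$, the space $\Hom(Y,Z)$ is, up to a $q$-shift, the homology of the closure of $Y^\vee\star Z$, where $Y^\vee$ is the dual complex. In particular, such spaces are multiplicative under $\sqcup$. Sliding a tangle over or under other strands is natural with respect to all of these morphisms \cite[\S6]{MWW22}.

A \emph{matching} is a crossingless tangle $a$ from $0$ to $n$ points without closed components. A complex is \emph{split} if each of its terms is a finite sum of shifts of tangles $a\star\overline b$, with $a,b$ matchings. Closing tangles with matchings produces complexes of bimodules over Khovanov's arc algebras $H_n$, where $n$ is the number of points. These bimodules are projective on each side, $\star$ becomes tensor product, and split complexes correspond to complexes of finitely generated projective bimodules \cite{Kho02}.

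\subsection{Rozansky's projectors}

Let $\varepsilon\colon P^-_n\to\one_n$ be the bar resolution of $H_n$ relative to its idempotents, viewed as a split complex in degrees $h\leq0$. Its degree zero term is $\bigoplus_a q^{-n/2}a\star\overline a$, on which $\varepsilon$ is given by $n/2$ saddles. Let $\eta\colon\one_n\to P_n^+$ be the dual map. The following facts come from \cite{Roz10,Wil21} and the general theory of categorical idempotents \cite{Hog17}; see also \cite[\S2.2]{RSW25}.

\begin{prop}\label{prop:projectors}\leavevmode
\begin{enumerate}
\item The maps $\varepsilon\star Z$ and $Z\star\varepsilon$ are homotopy equivalences if $Z$ is split and bounded above. So are $\eta\star Z$ and $Z\star\eta$ if $Z$ is split and bounded below.
\item For bounded $Y$, part (1) gives equivalences $P^\pm\star Y\simeq P^\pm\star Y\star P^\pm\simeq Y\star P^\pm$. Their composite is natural in $Y$ and is the identity for $Y=\one$.
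\item For bounded $Y$, precomposition with $\eta\star Y$ is an isomorphism $\End(P^+\star Y)\cong\Hom(Y,P^+\star Y)$. The same holds for a juxtaposition of several copies of $P^+$.
\item The algebra $E_n:=\End(P_n^+)$ is the Hochschild cohomology of $H_n$. It is graded commutative, lives in degrees $h\geq0$, and its product can also be computed using $\star$. Its part in degree $h=0$ is the center of $H_n$, which is spanned by $1$ and nilpotent elements of negative $q$-degree.
\item Fix $c\geq0$. For $l\gg0$, the complex $T^{-l}$ is equivalent to a bounded complex whose terms in degrees $\geq-c$ are split. Hence the cone of $P^-\star T^{-l}\to T^{-l}$ is equivalent to a complex in degrees $<-c$. Dually, the cone of $T^l\to T^l\star P^+$ is equivalent to a complex in degrees $\geq c$.
\end{enumerate}
\end{prop}

\subsection{Skein lasagna modules and the Kirby color}\label{ss:lasagna}

A \emph{filling} of a $4$-manifold $X$ with boundary link $L$ consists of disjoint input balls in $X$, a framed oriented surface $F$ in their complement that meets $\partial X$ in $L$, and a label in the Khovanov homology of each input link. Its bidegree is the total bidegree of the labels plus $(0,\chi(F))$. The module $\Sk(X;L)$ is spanned by fillings, modulo isotopy, linearity in the labels, and evaluation of the part of a filling inside a ball. We omit $L$ when it is empty.

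Embeddings of $4$-manifolds induce maps that preserve empty fillings. Removing a ball does not change $\Sk(X)$, and union of fillings gives an isomorphism
\begin{equation}\label{eq:sum}
\Sk(X)\otimes\Sk(X')\cong\Sk(X\#X') ,
\end{equation}
see \cite[Proposition 2.1 and Corollary 7.3]{MN22}.

Let $X$ be obtained from $X_1$ by attaching $2$-handles along $K=K_1\cup\cdots\cup K_r$. For a tuple $n$ of even integers $n_i\geq 0$, let $K^n$ be the cable with $n_i$ alternately oriented strands along $K_i$, and put $|n|=\sum n_i$. Consider the summand of $\Sk(X)$ spanned by fillings that meet each cocore algebraically zero times. The \emph{$2$-handle formula} \cite{MN22}, \cite[\S3.1]{MaWW23} identifies it with the quotient of $\bigoplus_n q^{|n|}\Sk(X_1;K^n)$ by the relations
\begin{equation}\label{eq:relations}
\sigma y=y,\qquad Ay=0,\qquad A^\bullet y=y .
\end{equation}
Here $\sigma$ braids parallel strands, preserving the pattern of orientations. The maps $A$ and $A^\bullet$ create two adjacent strands along an undotted or a dotted annulus.

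When $X_1=B^4$, this quotient is the Khovanov homology of $K$ colored by the even Kirby object $\omega_0$ \cite[Theorem C]{HRW22}:
\begin{equation}\label{eq:kirby}
\Kh(K^{\omega_0})=\colim_n\ q^{|n|}\,\mathrm{Sym}_n\Kh(K^n).
\end{equation}
Here $\mathrm{Sym}_n$ is the product of the symmetrizing (Jones--Wenzl) idempotents of the cables, and the transition maps are $\mathrm{Sym}\circ A^\bullet$. The idempotent $\mathrm{Sym}_n$ absorbs braids, kills the image of $A$, and fixes every class that is killed by all undotted annular caps. The map $\mathrm{Sym}\circ A^\bullet$ does not depend on the position of the new strands within a cable.

We write $\theta_n\in\Kh^{0,-|n|}(K^n)$ for the class of $|n|/2$ dotted annuli joining adjacent strands. It represents the empty filling. Undotted caps kill it, so $\mathrm{Sym}_n\theta_n=\theta_n$.

\section{Eigenmaps from the Kirby color}

In this section we construct the maps $\alpha_j$, and use them to compare $P^-$, $P^+$, and a Kirby-colored belt.

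\subsection{The construction}

Let $U$ be the $(+1)$-framed unknot, so that $U^n$ is the closure of $T_n^{-1}$. We use the following result. Ren orients the strands in parallel, so his bidegrees exceed ours by $(n^2/2,3n^2/2)$.

\begin{thm}[{\cite[Theorem 2.1(1), Corollary 2.2]{Ren23}}]\label{thm:ren}
Let $0\leq j\leq n$ be even. The group $\Kh^{-j^2/2,q}(U^n)$ is zero for $q<-j^2/2-j-n$, and is a line $\Lambda_{j,n}$ for $q=-j^2/2-j-n$. For $n\geq j+2$, a dotted annulus induces an isomorphism $\Lambda_{j,n-2}\to\Lambda_{j,n}$.
\end{thm}

\begin{prop}[Eigenmaps]\label{prop:eigenmaps}
For all even $j,n\geq0$ there are maps $\alpha_j\in\Hom(\one_n,T_n)$ of homological degree $j^2/2$ with the following properties.
\begin{enumerate}
\item If $u$ is a cup from $n-2$ to $n$ points, the isotopy $T_n\star u\simeq u\star T_{n-2}$ identifies $\alpha_j\star u$ with $\pm\,u\star\alpha_j$.
\item For $n=j$, the map $\alpha_j$ is an isomorphism onto the identity resolution of $T_j$, which is the top term of its cube of resolutions.
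\end{enumerate}
Moreover, $e_{\CP^2}\neq0$.
\end{prop}

\begin{proof}
Undotted caps preserve bidegrees, so they kill $\Lambda_{j,n}$. For $n>j$ this follows from Theorem~\ref{thm:ren}. For $n=j>0$ it holds because the complex of $U^{j-2}$ begins in homological degree $-(j-2)^2/2$. Thus $\mathrm{Sym}_n$ fixes $\Lambda_{j,n}$, and Theorem~\ref{thm:ren} shows that $\Lambda_{j,j}$ injects into the colimit $\Kh(U^{\omega_0})$. For $j=0$ this says that $e_{\CP^2}\neq0$.

Choose a homogeneous functional on $\Kh(U^{\omega_0})$ that is nonzero on $\Lambda_{j,j}$, and pull it back to functionals $f_n$ on $\Kh(U^n)$. These satisfy
\begin{equation}\label{eq:functionals}
f_n\circ A=0,\qquad f_n\circ A^\bullet=f_{n-2}.
\end{equation}
Since $\Hom(\one_n,T_n)$ is dual to $\Kh(U^n)$ up to a $q$-shift, $f_n$ defines a map $\alpha_j$ of the stated degree.

Similarly, $\Hom(u,T_n\star u)\cong\Hom(u,u\star T_{n-2})$ is dual to $\Kh(O\sqcup U^{n-2})$, where $O$ is a split unknot with $\Kh(O)=\Q[x]/(x^2)$. Up to sign, $\alpha_j\star u$ corresponds to the composite of $f_n$ with the saddle $O\sqcup U^{n-2}\to U^n$. This saddle sends $1\otimes y$ to $Ay$ and $x\otimes y$ to $A^\bullet y$. Up to sign, $u\star\alpha_j$ corresponds to the functional $1\otimes y\mapsto0$, $x\otimes y\mapsto f_{n-2}(y)$. So (1) is a restatement of \eqref{eq:functionals}.

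For $n=j$, the degree of $\alpha_j$ forces it to land in the identity resolution. It is therefore an element of $\End(\one_j)=\Q[x_1,\ldots,x_j]/(x_i^2)$. The line $\Lambda_{j,j}$ is spanned by $x^{\otimes j}$ in the identity resolution of $U^j$, and pairing with this class extracts the constant term of $\alpha_j$, up to sign. That term is nonzero, which gives (2).
\end{proof}

Write $Q_j:=\Cone(\alpha_j)$.

\begin{lem}\label{lem:koszul}
On $n$ strands, $Q_2\star Q_4\star\cdots\star Q_n$ is equivalent to a bounded split complex.
\end{lem}

\begin{proof}
Let $\mathcal I_j$ consist of the complexes equivalent to bounded complexes whose terms have at most $j$ through-strands. It is closed under cones. It suffices to show that $Q_j\star\mathcal I_j\subset\mathcal I_{j-2}$ for $j\geq2$.

A crossingless tangle with $j'\leq j$ through-strands has the form $u\star Y$, where $u$ is a composite of cups starting from $j'$ points. Proposition~\ref{prop:eigenmaps}(1) gives $Q_j\star u\star Y\simeq u\star Q_j\star Y$, where the second $Q_j$ is on $j'$ strands. If $j'<j$, this lies in $\mathcal I_{j-2}$. If $j'=j$, Proposition~\ref{prop:eigenmaps}(2) lets us cancel the two identity terms of $Q_j$ by Gaussian elimination, with the same conclusion.
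\end{proof}

\subsection{Local complexes}

\begin{definition}
A complex $Z$ is \emph{local} if $\alpha_0\star Z\colon Z\to T\star Z$ is a homotopy equivalence. For local $Z$ and even $j\geq2$, set
\[
\beta_j(Z):=\big((\alpha_0\star Z)^{-1}\circ(\alpha_j\star Z)\big)^2\in\End(Z).
\]
\end{definition}

Local complexes are closed under cones. By Proposition~\ref{prop:eigenmaps} each $a\star\overline b$ is local, and hence so is every split complex that is bounded above or below. The map $\beta_j$ has homological degree $j^2$ and commutes with all chain maps between local complexes. For bounded $Y$ and any composite of cups $u$, we have
\begin{equation}\label{eq:beta}
\beta_j(Z\star Y)=\beta_j(Z)\star Y,\qquad \beta_j(u\star Z)=u\star\beta_j(Z).
\end{equation}
The square in the definition removes the sign from the second identity.

\begin{lem}[Nilpotence criterion]\label{lem:criterion}
Consider a closed diagram with one empty box on $n$ strands, whose other boxes contain arbitrary complexes. Let $C(Z)$ be the complex of vector spaces obtained by inserting $Z$ in the empty box. If $\beta_2,\ldots,\beta_n$ act locally nilpotently on the homology of $C(P^+)$, then $C(P^-)\to C(P^+)$ is a quasi-isomorphism.
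\end{lem}

\begin{proof}
Call $Z$ \emph{torsion} if it is local and $\beta_2(Z),\ldots,\beta_n(Z)$ act locally nilpotently on the homology of $C(Z)$. This property is preserved by shifts, equivalences and cones. In particular, if $Z$ is torsion then so are $T\star Z\simeq Z$ and $Q_j\star Z$.

The complex $P^+$ is torsion by hypothesis. The complex $P^-$ is torsion because it is a union of bounded split subcomplexes, on each of which $\beta_j$ is nilpotent for degree reasons. Hence $\Pi:=\Cone(P^-\to P^+)$ is torsion.

Suppose that $Z$ is torsion and $C(Q_j\star Z)$ is acyclic, where $2\leq j\leq n$. Then $\beta_j(Z)$ acts both bijectively and locally nilpotently on the homology of $C(Z)$, so $C(Z)$ is acyclic. Now $Q_2\star\cdots\star Q_n\star\Pi$ is contractible by Lemma~\ref{lem:koszul} and Proposition~\ref{prop:projectors}(1). Removing the factors $Q_j$ one at a time shows that $C(\Pi)$ is acyclic.
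\end{proof}

\subsection{Kirby belts}

Let $\mu$ be a $0$-framed circle around the strands of $\one_n$. For even $m$, dotted annuli define a map $\theta_m\colon\one_n\to\one_n\cup\mu^m$. The next result is due to Sullivan--Zhang \cite{SZ24}; see also \cite[\S2.3]{RSW25}.

\begin{thm}\label{thm:SZ}
Let $L$ be a link diagram with a box containing $\one_n$, and let $\mu$ encircle the strands next to the box. Then $\eta$ induces an isomorphism
\[
\Kh(L\cup\mu^{\omega_0})\xrightarrow{\ \cong\ }\Kh\big(L(P_n^+)\cup\mu^{\omega_0}\big),
\]
where $L(P^+_n)$ has $P_n^+$ in the box and both sides are colimits as in \eqref{eq:kirby}.
\end{thm}

\begin{cor}\label{cor:belt}
For every $l\geq1$ there is an $m$ such that $\theta_m\colon\one_n\to\one_n\cup\mu^m$ factors, up to homotopy, through $\alpha_0^{\star l}\colon\one_n\to T_n^l$.
\end{cor}

\begin{proof}
For matchings $a,b$, the space $\Hom(Q_0,a\star\overline b)$ is a shift of $\Hom(Q_0\star b,a)=0$. So precomposition with $\alpha_0$ is an isomorphism $\Hom(T,Z)\to\Hom(\one,Z)$ whenever $Z$ is split and bounded below. This applies to $Z=P^+\cup\mu^m$. By Theorem~\ref{thm:SZ} for the closures of $T^{-1}$ and $\one$, it follows that
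\[
\alpha_0^*\colon\Hom(T,\one\cup\mu^{\omega_0})\longrightarrow\Hom(\one,\one\cup\mu^{\omega_0})
\]
is an isomorphism. In particular the class of $\id_{\one}$ lies in its image. Thus $\theta_m=\psi\circ\alpha_0$ for some finite $m$ and some $\psi\colon T\to\one\cup\mu^m$. Stacking $l$ copies gives $\theta_{lm}=\psi^{\star l}\circ\alpha_0^{\star l}$.
\end{proof}

\section{A conservation law}\label{sec:conservation}

In this section we prove Theorem~\ref{thm:D}. We first study $\beta_j$ on a row of projectors, and then apply the result to the strands entering a $1$-handle.

\subsection{Rows of projectors}

Fix even integers $n_1,\ldots,n_r\geq 0$ and $j\geq2$, and consider words in the $2r$ letters $t_i,\overline t_i$. To $t_i$ assign $P^+_{n_i}$, and to $\overline t_i$ assign its rotation through $180^\circ$. Rotation preserves the alternating pattern of orientations, and it identifies the endomorphism algebra of the second complex with $E_{n_i}$.

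For a word $w$, let $P_w$ be the juxtaposition of the complexes assigned to its letters, with unit $\eta\colon\one\to P_w$. By Proposition~\ref{prop:projectors}(3), the algebra $E_w:=\End(P_w)$ is the tensor product of the algebras $E_{n_i}$ over the letters of $w$. Since $P_w$ is split, we can define
\[
b_w:=\beta_j(P_w)\in E_w .
\]
For the empty word, $b_\emptyset=0$ for degree reasons. For a matching $a$ of the strands of $w$, define
\[
r_a\colon E_w\to\Hom(a,P_w\star a),\qquad r_a(\gamma)=(\gamma\circ\eta)\star a .
\]
By Proposition~\ref{prop:projectors}(3), $\ker r_a$ consists of the elements that act null-homotopically on $P_w\star a$. Put $J_w:=\bigcap_a\ker r_a$.

\begin{lem}[Conservation]\label{lem:conservation}
For words $u,w,v$, regard $b_{uv}$ as an element of $E_u\otimes E_w\otimes E_v$ by inserting $1$ in the middle. Then
\[
b_{uwv}-b_{uv}\in E_u\otimes J_w\otimes E_v .
\]
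\end{lem}

\begin{proof}
Fix $a$, put $a'=\one\sqcup a\sqcup\one$, and consider the local complexes
\[
Z_0=a'\star P_{uv}=P_u\sqcup a\sqcup P_v,\qquad Z_1=P_{uwv}\star a'=P_u\sqcup(P_w\star a)\sqcup P_v .
\]
By \eqref{eq:beta}, $\beta_j(Z_0)$ is the action of $b_{uv}$, and $\beta_j(Z_1)$ is the action of $b_{uwv}$. The unit of $P_w$ gives a chain map $Z_0\to Z_1$. It commutes with $\beta_j$, and with the action of $b_{uv}$ on the outer factors. Hence $b_{uwv}-b_{uv}$ vanishes after precomposition with $a'\to Z_0\to Z_1$. Since
\[
\Hom(a',Z_1)=E_u\otimes\Hom(a,P_w\star a)\otimes E_v,
\]
this says that $\id\otimes r_a\otimes\id$ kills $b_{uwv}-b_{uv}$.
\end{proof}

Now let $R$ be a commutative $\Q$-algebra. Let $\pi_i\colon E_{n_i}\to R$ be algebra maps that kill all homogeneous nilpotent elements, in particular those of odd homological degree. Multiplying these maps over the letters of a word $w$ gives $\pi_w\colon E_w\to R$. The \emph{exponent vector} of $w$ is the vector in $\Q^r$ whose $i$-th entry is the number of letters $t_i$ minus the number of letters $\overline t_i$.

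\begin{prop}\label{prop:polynomial}
Suppose that $w_1,\ldots,w_k$ are words whose exponent vectors span $\Q^r$, and that $\pi_{w_s}(J_{w_s})=0$ for all $s$. Then $\pi_i\big(\beta_j(P^+_{n_i})\big)=0$ for all $i$.
\end{prop}

\begin{proof}
Define a linear map from the free algebra on our letters,
\[
\varphi\colon\Q\langle t_i,\overline t_i\rangle\to R,\qquad \varphi(w)=\pi_w(b_w).
\]
Let $I$ be the ideal generated by the elements $t-1$, where $t$ is a letter. Let $I'\subset I$ be the ideal generated by the elements $t_i\overline t_i-1$ and $w_s-1$.

\emph{Step 1: $\varphi(I')=0$.} Let $w=t_i\overline t_i$, and let $a$ consist of $n_i$ nested cups. Straightening these cups identifies $\Hom(a,P_w\star a)$ with $\Hom(\one,P^+\star P^+)\cong E_{n_i}$. By Proposition~\ref{prop:projectors}(4), this turns $r_a$ into multiplication, up to Koszul signs. So $\pi_w=\pi_i\circ r_a$, and $\pi_w(J_w)=0$. For this $w$ and for each $w=w_s$, Lemma~\ref{lem:conservation} now gives $\varphi(uwv)=\varphi(uv)$ for all words $u,v$.

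\emph{Step 2: $\varphi(I^d)=0$ for $d>j^2$.} For a letter $t$, let $\lambda\colon E_t\to\Q$ be the projection to bidegree $(0,0)$. We have $P_t\star a\simeq a$, so $r_a(1)\neq0$. Hence the bigraded subspace $J_t$ lies in $\ker\lambda$. By Lemma~\ref{lem:conservation}, applying $\lambda$ to one tensor factor of $b_w$ therefore deletes the corresponding letter from $w$. For a word $w=t^{(1)}\cdots t^{(d)}$, expanding both sides shows that
\[
\varphi\big((t^{(1)}-1)\cdots(t^{(d)}-1)\big)
=\big((\pi_{t^{(1)}}-\lambda)\otimes\cdots\otimes(\pi_{t^{(d)}}-\lambda)\big)(b_w),
\]
where the factors on the right are multiplied in $R$. By Proposition~\ref{prop:projectors}(4), each map $\pi_t-\lambda$ vanishes in homological degrees $\leq 0$. Since $b_w$ has homological degree $j^2$, the right side is zero when $d>j^2$. Such products, of length at least $d$, span $I^d$.

\emph{Step 3.} The space $I/I^2$ has a basis indexed by the letters, and the class of $w-1$ counts the letters of $w$. Our hypothesis on exponent vectors thus gives $I=I'+I^2$. By induction, $I=I'+I^d$ for every $d$. Steps 1 and 2 give $\varphi(I)=0$, so $\varphi(t_i)=\varphi(1)=0$.
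\end{proof}

\begin{remark}
Step 2 says that $\varphi$ is a polynomial map in the sense of \cite{Pas79}. Step 3 is the usual proof that rational polynomial maps are constant on a group with vanishing first Betti number.
\end{remark}

\subsection{Kirby diagrams with boxes}

Let $W_1=\natural^k(S^1\times B^3)$, and let $B$ be a $4$-ball obtained from $W_1$ by attaching $k$ cancelling $2$-handles. The boundaries of their cocores are the dotted circles of a Kirby diagram. They span disjoint disks in $\partial B=S^3$. A framed link $K=K_1\cup\cdots\cup K_r\subset\partial W_1$ in general position becomes a link in $S^3$. We draw it with the blackboard framing, crossing each disk vertically. An intersection of $K$ with one of the disks is called a \emph{pass}.

\begin{definition}\label{def:D}
In the diagram of a cable $K^n$, place a \emph{handle box} on all the strands through each disk. Directly above it, place one \emph{pass box} on the $n_i$ strands of each pass of a component $K_i$. A pass box is upright if $K_i$ points upward, and is rotated through $180^\circ$ otherwise. For $Z,Z'\in\{P^-,\one,P^+\}$, let $D(Z;Z')$ be the complex with $Z$ in every handle box and $Z'$ in every pass box.
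\end{definition}

Let $\HH$ be the homology of $D(P^-;P^+)$. Each pass of $K_i$ gives an action of $E_{n_i}$ on $\HH$.

\begin{lem}\label{lem:slide}
An element $\gamma\in E_{n_i}$ of even homological degree acts in the same way at all passes of $K_i$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:projectors}(3) and (5), for large $l$ we can write
\[
\gamma=(\alpha_0^{\star l}\star P^+)^{-1}\circ(\widetilde\gamma\star P^+),\qquad\widetilde\gamma\in\Hom(\one,T^l).
\]
Insert $T^l$ next to one pass box, and slide it along the cable to the corresponding position next to another. This takes planar isotopies, slides over and under other strands, and slides through boxes containing $P^\pm$. For the latter we use Proposition~\ref{prop:projectors}(2). Each step is a homotopy equivalence, is natural for maps $\one\to T^l$, and is the identity when $T^l$ is replaced by $\one$. The composite therefore carries the insertions of $\widetilde\gamma$ and $\alpha_0^{\star l}$ at the first pass to their insertions at the second. So the two ratios agree.
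\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The actions at all passes generate a graded commutative algebra of operators on $\HH$. Its homogeneous locally nilpotent elements span an ideal, all of whose elements are locally nilpotent. The quotient $R$ is commutative, since odd elements square to zero. By Lemma~\ref{lem:slide}, we obtain maps $\pi_i\colon E_{n_i}\to R$ that do not depend on a choice of pass. (Each component has a pass, because its homology class is nonzero.)

The pass boxes above the $s$-th handle box spell a word $w_s$, so this part of the diagram is $P_{w_s}\star P^-$. A homogeneous element $\gamma\in J_{w_s}$ acts null-homotopically on $P_{w_s}\star a\star\overline b$ for all matchings $a,b$. Let $P^-_{\geq-c}\subset P^-$ be the subcomplex in degrees $\geq-c$. It is built from $c+1$ split terms, so $\gamma^{c+1}$ acts null-homotopically on $P_{w_s}\star P^-_{\geq-c}$. Since we glue using direct sums, every class in $\HH$ comes from one of these subcomplexes. Thus $\gamma$ is locally nilpotent on $\HH$, and $\pi_{w_s}(J_{w_s})=0$.

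The exponent vector of $w_s$ lists the intersection numbers of the $K_i$ with the $s$-th disk. These vectors span $\Q^r$, because the $K_i$ are homologically independent. By Proposition~\ref{prop:polynomial}, every $\beta_j$ acts locally nilpotently on $\HH$ at every pass.

We now apply Lemma~\ref{lem:criterion} to replace $P^+$ by $P^-$ in one pass box at a time. Each replacement is a quasi-isomorphism that commutes with the operators at the other boxes, so the hypothesis of that lemma persists.
\end{proof}

\section{Skein lasagna modules of 2-handlebodies}

In this section we prove Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C}. Throughout, $W$ is obtained from $W_1$ by attaching $2$-handles along $K$, and $H_2(W;\Q)=0$. Equivalently, $K$ satisfies the hypothesis of Theorem~\ref{thm:D}.

\subsection{The top homological degree}

Distinguish one pass of each component. Let $C^-$ be the complex of $K^n$ with $P^-$ in the distinguished boxes and $\one$ in all other boxes.

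Suppose we put split tangles $a_i\star\overline{b_i}$ in the distinguished boxes instead. We can then retract each $a_i$ along its cable until it meets $\overline{b_i}$ from the other side, and the result is an unlink. For $a=b$, it has $|n|/2$ components. Its class of lowest $q$-degree, placed in the degree zero terms of the projectors, defines an element $\theta_a\in H^{0,-|n|}(C^-)$.

\begin{lem}\label{lem:top}
The map $D(P^-;P^-)\to C^-$ induced by $\varepsilon$ is a quasi-isomorphism. The homology of $C^-$ vanishes for $h>0$, and $H^{0,-|n|}(C^-)$ is spanned by any one of the $\theta_a$. Consequently,
\[
\HH^{h,*}=0\quad\text{for }h>0,\qquad\dim\HH^{0,-|n|}\leq1 .
\]
\end{lem}

\begin{proof}
The projectors in the handle boxes can be removed by Proposition~\ref{prop:projectors}(1), since split complexes sit on top of them. Next, travel along a cable from its distinguished box. For each term of the projector in that box, we can retract a matching until it reaches the next pass box, where it kills $\Cone(\varepsilon)$. Passing to cones and then to the union of the $P^-_{\geq-c}$ shows that the projector in this next box can be removed. Repeating the argument proves the first claim.

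Filter $C^-$ by the homological degree in the projectors. The subquotients are sums of complexes of unlinks, and the homology of an unlink lies in degree $h=0$. So $C^-$ has no homology for $h>0$, and $H^0(C^-)$ is the cokernel of the map from the homology of the degree $-1$ terms to that of the degree $0$ terms. In $q$-degree $-|n|$, it is spanned by the $\theta_a$.

Let $a$ and $b$ differ by one saddle on one cable. This saddle indexes a summand $a\star\overline b$ of degree $-1$ in the bar resolution, whose unlink has $|n|/2-1$ components. The differential maps it to the summands $a\star\overline a$ and $b\star\overline b$, each time by splitting one circle. Since splitting sends $x$ to $x\otimes x$, we find $\theta_a=\pm\theta_b$. Any two matchings are connected by saddles. The final statement follows from Theorem~\ref{thm:D}.
\end{proof}

If $a$ joins adjacent pairs of strands, then $\varepsilon$ sends $\theta_a$ to $\pm\theta_n$. Indeed, dotted births, followed by stretching along the cables and by the saddles of $\varepsilon$, trace out the dotted annuli.

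\subsection{The empty filling}

Let $K(l)$ be obtained from $K$ by inserting $l$ right-handed full twists directly below each handle box. Such twists extend over $W_1$, by rotating the $B^3$ factors of the $1$-handles. So $K(l)$ is another Kirby diagram for $W$. We use it to approximate the $1$-handles, as in \cite{Wil21,MMSW23}.

\begin{lem}\label{lem:theta}
For fixed $n$ and $l\gg0$, the class $\theta_n\in\Kh(K(l)^n)$ is nonzero.
\end{lem}

\begin{proof}
Form $D$ and $C^-$ from the diagram $K(l)$, and consider
\[
H^0(C^-)\cong H^0\big(D(P^-;P^-)\big)\longrightarrow H^0\big(D(P^-;\one)\big)\longrightarrow\Kh^0(K(l)^n).
\]
The first arrow is injective by Theorem~\ref{thm:D}. The second is an isomorphism for $l\gg0$ by Proposition~\ref{prop:projectors}(5), since the rest of the diagram does not depend on $l$. Fix such an $l$. It remains to show that $\theta_a\neq0$ in $H^0(C^-)$.

Let $K'$ be $K(l)$ with every framing raised by $f$, using twists next to the distinguished boxes. The map $\alpha_0^{\star f}$ induces an equivalence $T^{-f}\star P^-\to P^-$, which restricts to an equivalence on each term of $P^-$. So $\theta_a$ is nonzero for $K(l)$ if and only if it is nonzero for $K'$.

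Any crossing can be changed by a right-handed full twist on two strands. For $f\gg0$, the link $K'\subset S^3$ is therefore obtained from a $0$-framed unlink by right-handed full twists on one or two strands. Each twist is realized by sliding over a $(+1)$-framed unknot. Hence the manifold obtained from $B^4$ by attaching $2$-handles along $K'$ embeds in a connected sum of copies of $\CP^2$. Its empty filling is nonzero by Proposition~\ref{prop:eigenmaps} and \eqref{eq:sum}. So $\theta_n\neq0$ for $K'$, and then $\theta_a\neq0$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
Suppose that $e_W=0$. In the $2$-handle formula for $W_1\subset W$, the empty filling is then a finite combination of the relations \eqref{eq:relations}. Choose $n$ so that these involve only cables $K^{n'}$ with $n'\leq n$.

For each $l$, the diagram $K(l)$ provides an embedding $W_1\subset B^4$, and hence maps $\Sk(W_1;K^{n'})\to\Kh(K(l)^{n'})$. They commute with $\sigma$, $A$ and $A^\bullet$. Follow them by dotted annuli up to the cable $K(l)^n$, and then by $\mathrm{Sym}_n$. By \S\ref{ss:lasagna}, the resulting map respects all the relations in question and sends the empty filling to $\theta_n$. So $\theta_n=0$ in $\Kh(K(l)^n)$ for every $l$, contradicting Lemma~\ref{lem:theta}.
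\end{proof}

\subsection{Belts around a 1-handle}

For the second part of Theorem~\ref{thm:C}, we must convert relations in the homology of $D(P^-;\one)$ into relations between fillings. We will enclose $W_1$ in a ball, whose boundary meets the fillings in extra circles parallel to the dotted circles. The next lemma deals with these circles. Related naturality statements are proved in \cite{RSW25}.

Let $\nu$ consist of parallel $0$-framed circles around $\one_N$, with arbitrary orientations, and put $M_N=\one_N\cup\nu$. For a tangle $Y$ from $0$ to $N$ points, let $c_Y\colon Y\to M_N\star Y$ be the cobordism that creates $\nu$ below $Y$ and then lifts it over $Y$.

\begin{lem}\label{lem:rho}
There is a chain map $\rho\colon P_N^-\to M_N$ such that, for every such $Y$, the map $(\rho\star Y)\circ(\varepsilon\star Y)^{-1}$ is homotopic to a nonzero multiple of $c_Y$.
\end{lem}

\begin{proof}
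We work in the derived categories of bimodules over the arc algebras. For a tangle $Y$ from $N'$ to $N$ points, sliding $\nu$ gives an isomorphism
\[
\kappa_Y\colon M_N\star Y\to Y\star M_{N'},
\]
compatible with stacking. For matchings, these isomorphisms commute with cobordisms. So the homology of $M_N$ is the bimodule $H_N\otimes\Kh(\nu)$, concentrated in degree $h=0$, and hence $M_N\cong H_N\otimes\Kh(\nu)$. Let $1_\nu\in\Kh(\nu)$ be the class of the spanning disks, which spans the top $q$-degree. Define the split injection
\[
\rho_N:=\id\otimes1_\nu\colon H_N\to M_N .
\]
Since $P^-_N$ is a projective resolution of $H_N$, a chain map $\rho$ represents $\rho_N$.

Let $Y$ be a braid, a cup or a cap. Its algebra of endomorphisms of degree $h=0$ is the center of an arc algebra if $Y$ is a braid, by invertibility. For a cup or a cap, adjunction identifies it as a graded space with such a center tensored with $\Q[x]/(x^2)$. In each case it vanishes in positive $q$-degrees and is one-dimensional in $q$-degree zero. Therefore the maps
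\[
Y\to Y\star M_{N'}\cong Y\otimes\Kh(\nu)
\]
of the same bidegree as $Y\star\rho_{N'}$ form a line. The split injection $\kappa_Y\circ(\rho_N\star Y)$ lies on this line, so it is a nonzero multiple of $Y\star\rho_{N'}$.

Any tangle $Y$ from $0$ to $N$ points is a composite of braids, cups and caps with alternating boundaries: conjugate the pieces of a Morse decomposition by braids. By induction, $\kappa_Y\circ(\rho_N\star Y)$ is a nonzero multiple of $Y\star\rho_0=\kappa_Y\circ c_Y$. Since $Y$ is a bounded complex of projective $H_N$-modules, this identity holds up to homotopy.
\end{proof}

\subsection{Passing to the double}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
Take $W_1$ in the interior of $W$. Since $W$ is simply connected, the spine of $W_1$ is homotopic, and hence isotopic, to a standard wedge of circles in a coordinate ball. So we may choose the ball $B\supset W_1$ inside $W$, and we use this ball to draw the diagram. Its cancelling $2$-handles may intersect the cores of the $2$-handles of $W$.

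Let $F_1,\ldots,F_p$ be fillings of $W$ of bidegree $(h,q)$, where $p=1$ if $h>0$, and $p=2$ if $(h,q)=(0,0)$. It suffices to show that they are linearly dependent in $\Sk(DW)$.

\emph{Step 1: normal form.} As in \cite{MaWW23}, we may assume that $F_i$ meets the $2$-handles of $W$ in parallel cores. Its algebraic intersection with each cocore is zero, because $H_2(W)=0$, so these cores are bounded by some $K^n$. The relation $A^\bullet y=y$ allows us to use the same $n$ for all $i$.

We may further assume that $F_i$ meets each $1$-handle in the product of a tangle $Y$ with an interval, and that the slightly shrunken $0$-handle is its only input ball. The tangles $Y$ depend on $i$ and on the handle. The input link is $K^n$ with $Y\star\overline Y$ in each handle box; let $y_i$ be its label. Seen in $B$, the part of the surface in $W_1$ is given in each handle box by the cobordism $\ev\colon Y\star\overline Y\to\one$ that spins $Y$ through a half turn. Define
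\[
g_Y:=(P^-\star\ev)\circ\big((\varepsilon\star Y)^{-1}\star\overline Y\big)\colon\ Y\star\overline Y\longrightarrow P^- .
\]
This has the same degree as $\ev$. Applying it to $y_i$ in every handle box gives a class $z_i\in H^{h,q-|n|}\big(D(P^-;\one)\big)$.

\emph{Step 2: a relation.} By Lemma~\ref{lem:top}, some nontrivial linear combination $z$ of the $z_i$ maps to zero in $\HH$. This already happens when the handle boxes contain bounded subcomplexes $P^-_{\geq-c}$. With these bounded complexes in place, Proposition~\ref{prop:projectors}(5) shows that applying $T^l\to T^l\star P^+$ in all pass boxes is injective on homology in degree $h$, for $l\gg0$. Since
\[
(T^l\star\eta)\circ\alpha_0^{\star l}=(\alpha_0^{\star l}\star P^+)\circ\eta,
\]
the class $z$ is killed by inserting $\alpha_0^{\star l}$ at all passes. By Corollary~\ref{cor:belt}, it is then killed by a map $\Theta$ that inserts some $\theta_m$ at each pass, along a meridian $\mu$ of $K$.

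\emph{Step 3: adding belts to the fillings.} The double $DW$ is obtained from $W$ by attaching $2$-handles along $0$-framed meridians of the $K_i$, followed by $3$- and $4$-handles \cite[Example 4.6.3]{GS99}. So our meridians $\mu$ bound disjoint framed disks in $DW\smallsetminus\operatorname{int}W_1$ that miss the cores attached along $K$.

Modify $F_i$ by replacing its label with $\Theta y_i$, and capping the new belts with parallel copies of these disks. By the relation $A^\bullet y=y$, the resulting filling $F_i'$ equals $F_i$ in $\Sk(DW)$. The fillings $F_i'$ all have the same surface outside $W_1$.

\emph{Step 4: evaluation in $B$.} By transversality, this common surface meets the cancelling $2$-handles of $B$ in parallel copies of their cocores. It therefore meets $\partial B$ in $K^n$, the belts of Step 3, and a family $\nu$ of circles around each handle box. Evaluating the part of $F_i'$ inside $B$ gives a label $y_i'$ in the Khovanov homology of this link. The label is obtained from $\Theta y_i$ by applying
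\[
(M_N\star\ev)\circ(c_Y\star\overline Y)
\]
in each handle box, where the births in $c_Y$ account for the cocores.

By Lemma~\ref{lem:rho}, this map is a nonzero multiple of $\rho\circ g_Y$. The maps $g_Y$ commute with $\Theta$, as they have disjoint supports. Hence $y_i'$ is a nonzero multiple of $\rho(\Theta z_i)$, where $\rho$ is applied in every handle box and does not depend on $i$. Since $\Theta z=0$, the labels $y_i'$ are linearly dependent. The fillings $F_i'$ agree outside $B$, so they too are linearly dependent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Turning the decomposition upside down if necessary, we may assume that it has no $3$-handles. It then has a single $4$-handle, whose complement $W$ is contractible. We have $\Sk(W)\cong\Sk(\Sigma)$ and $DW=\Sigma\#(-\Sigma)$. By \eqref{eq:sum}, the map $\Sk(W)\to\Sk(DW)$ is
\[
\Sk(\Sigma)\to\Sk(\Sigma)\otimes\Sk(-\Sigma),\qquad v\mapsto v\otimes e_{-\Sigma}.
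\]
Theorem~\ref{thm:C}(1), applied to $W$ and to $-W$, shows that $e_\Sigma\neq0$ and that this map is injective. The result now follows from Theorem~\ref{thm:C}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $X\#\Sigma'$ has a decomposition without $1$-handles, or without $3$-handles. By Theorem~\ref{thm:A} and \eqref{eq:sum}, $e_X\otimes e_{\Sigma'}\neq0$. So $v\mapsto v\otimes e_{\Sigma'}$ embeds $\Sk^{0,0}(X)$ in the line $\Sk^{0,0}(X\#\Sigma')$, contradicting Theorem~\ref{thm:input}. The case $\Sigma'=S^4$ is the statement for $X$ itself.
\end{proof}

\section{Future directions}

We close with three questions that our argument leaves open.

\subsection{Negative homological degrees}
Is $\Sk(\Sigma)\cong\Q$ for every $\Sigma$ as in Theorem~\ref{thm:A}? Theorem~\ref{thm:D} holds in all degrees. However, $C^-$ has homology for $h<0$, and one would have to show that these classes contribute nothing to $\Sk(DW)$.

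\subsection{Other intersection forms}
Does every closed simply connected smoothable $4$-manifold have a smooth structure that needs $1$-handles? When $b_2>0$, the words $w_s$ no longer satisfy the hypothesis of Proposition~\ref{prop:polynomial}. Doubling can then lose everything, as $\Sk(S^2\times S^2)=0$ shows \cite{SZ24,RW24}.

\subsection{Counting 1-handles}
Theorem~\ref{thm:B} shows that one $1$-handle is necessary, but gives no better bound. Does the number required by the $m$-fold connected sum of $X$ tend to infinity with $m$?

\begin{thebibliography}{MMSW23}

\bibitem[Akb12]{Akb12} S.~Akbulut. The Dolgachev surface. \emph{Comment. Math. Helv.} 87, 2012.

\bibitem[AP26]{AP26} A.~Akhmedov and B.~D. Park. Homotopy four-spheres, projective planes, and circle surgery, 2026. arXiv:2612.08655.

\bibitem[BHPW23]{BHPW23} A.~Beliakova, M.~Hogancamp, K.~K. Putyra, and S.~M. Wehrli. On the functoriality of $\mathfrak{sl}_2$ tangle homology. \emph{Algebr. Geom. Topol.} 23, 2023.

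\bibitem[Bla10]{Bla10} C.~Blanchet. An oriented model for Khovanov homology. \emph{J. Knot Theory Ramifications} 19, 2010.

\bibitem[BN05]{BN05} D.~Bar-Natan. Khovanov's homology for tangles and cobordisms. \emph{Geom. Topol.} 9, 2005.

\bibitem[DLVW22]{DLVW22} A.~Daemi, T.~Lidman, D.~S. Vela-Vick, and C.-M.~M. Wong. Ribbon homology cobordisms. \emph{Adv. Math.} 408, 2022.

\bibitem[EH17]{EH17} B.~Elias and M.~Hogancamp. Categorical diagonalization of full twists. arXiv:1801.00191.

\bibitem[GS99]{GS99} R.~E. Gompf and A.~I. Stipsicz. \emph{4-manifolds and Kirby calculus}. Amer. Math. Soc., 1999.

\bibitem[GST10]{GST10} R.~E. Gompf, M.~Scharlemann, and A.~Thompson. Fibered knots and potential counterexamples to the Property 2R and Slice-Ribbon Conjectures. \emph{Geom. Topol.} 14, 2010.

\bibitem[HKK86]{HKK86} J.~Harer, A.~Kas, and R.~Kirby. Handlebody decompositions of complex surfaces. \emph{Mem. Amer. Math. Soc.} 62, 1986.

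\bibitem[Hog17]{Hog17} M.~Hogancamp. Idempotents in triangulated monoidal categories, 2017. arXiv:1703.01001.

\bibitem[HRW22]{HRW22} M.~Hogancamp, D.~E.~V. Rose, and P.~Wedrich. A Kirby color for Khovanov homology, 2022. arXiv:2210.05640.

\bibitem[Kho02]{Kho02} M.~Khovanov. A functor-valued invariant of tangles. \emph{Algebr. Geom. Topol.} 2, 2002.

\bibitem[Kir97]{Kir97} R.~Kirby, editor. Problems in low-dimensional topology. In \emph{Geometric topology (Athens, GA, 1993)}. Amer. Math. Soc., 1997.

\bibitem[MaWW23]{MaWW23} C.~Manolescu, K.~Walker, and P.~Wedrich. Skein lasagna modules and handle decompositions. \emph{Adv. Math.} 425, 2023. arXiv:2206.04616.

\bibitem[MMSW23]{MMSW23} C.~Manolescu, M.~Marengon, S.~Sarkar, and M.~Willis. A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds. \emph{Duke Math. J.} 172, 2023.

\bibitem[MN22]{MN22} C.~Manolescu and I.~Neithalath. Skein lasagna modules for 2-handlebodies. \emph{J. Reine Angew. Math.} 788, 2022.

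\bibitem[MWW22]{MWW22} S.~Morrison, K.~Walker, and P.~Wedrich. Invariants of 4-manifolds from Khovanov--Rozansky link homology. \emph{Geom. Topol.} 26, 2022.

\bibitem[Ope26]{Ope26} OpenAI. Exotic four-spheres detected by Khovanov homology. Preprint, 2026.

\bibitem[Pas79]{Pas79} I.~B.~S. Passi. \emph{Group rings and their augmentation ideals}. Lecture Notes in Math. 715, Springer, 1979.

\bibitem[Ren23]{Ren23} Q.~Ren. Lee filtration structure of torus links, 2023. arXiv:2305.16089.

\bibitem[Roz10]{Roz10} L.~Rozansky. A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$, 2010. arXiv:1011.1958.

\bibitem[RSW$^+$25]{RSW25} Q.~Ren, I.~Sullivan, P.~Wedrich, M.~Willis, and M.~Zhang. Khovanov skein lasagna modules with 1-dimensional inputs, 2025. arXiv:2510.05273.

\bibitem[RW24]{RW24} Q.~Ren and M.~Willis. Khovanov homology and exotic 4-manifolds, 2024. arXiv:2402.10452.

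\bibitem[SZ24]{SZ24} I.~A. Sullivan and M.~Zhang. Kirby belts, categorified projectors, and the skein lasagna module of $S^2\times S^2$, 2024. arXiv:2402.01081.

\bibitem[Wil21]{Wil21} M.~Willis. Khovanov homology for links in $\#^r(S^2\times S^1)$. \emph{Michigan Math. J.} 70, 2021.

\bibitem[Yas08]{Yas08} K.~Yasui. Elliptic surfaces without 1-handles. \emph{J. Topol.} 1, 2008.

\bibitem[Zem19]{Zem19} I.~Zemke. Knot Floer homology obstructs ribbon concordance. \emph{Ann. of Math.} 190, 2019.

\end{thebibliography}

\end{document}
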